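\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
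\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Spd}{\mathrm{Spd}\,}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Tr}{\mathrm{Tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}
\title{Locality of the mod $p$ Langlands correspondence for $\GL_3(\Qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p\geq 11$ and let $\rb$ be an absolutely irreducible three-dimensional mod $p$ representation of $\Gal(\overline{\Qp}/\Qp)$. We show that the representations of $\GL_3(\Qp)$ attached to $\rb$ by the generic part of the mod $p$ cohomology of Harris--Taylor Shimura surfaces are all direct sums of copies of a single admissible representation $\pi(\rb)$. It is independent of the number field, the unitary group, the level and the global Galois representation. For the proof we show that the $\cO^+/\varpi$-cohomology of the Igusa stack, extended by zero, is a Hecke eigensheaf on the whole stack of rank three bundles on the Fargues--Fontaine curve. An Euler class computation then lets us lift maps between Whittaker coefficients to maps between representations.
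\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Colmez's functor \cite{C} to $(\varphi,\Gamma)$-modules gives a local construction of the mod $p$ Langlands correspondence for $\GL_2(\Qp)$, and Emerton \cite{E} proved that the cohomology of modular curves realizes it. Breuil \cite{B} and Z\'abr\'adi \cite{Z} extended the functor to groups of higher rank. The version in \cite{Z} has one variable for each simple root, and is designed so that a representation can be recovered from its image. This is achieved there for extensions of irreducible principal series. Limitations of this functor are discussed in \cite{Mar}.

The representations one most wants to understand are the Hecke eigenspaces in the mod $p$ cohomology of Shimura varieties. They are attached to \emph{global} Galois representations. They can define a local correspondence only if, up to multiplicity, they depend on nothing but the restriction to a decomposition group at $p$. This is the locality problem; see \cite{CEGGPS,BHHMS,local}. For $\GL_2$ over unramified extensions of $\Qp$, certain invariants of the eigenspaces are known to be local, such as their diagrams \cite{DL} and their $(\varphi,\Gamma)$-modules \cite{BHHMS}. Strategies for the whole representation, one of them perfectoid, are explored in \cite{local}. In characteristic zero there are locality results in rank two for locally analytic vectors at de Rham points \cite{Pan,LSW}. In this paper we solve the mod $p$ problem for $\GL_3(\Qp)$ and irreducible local Galois representations, in the cohomology of the Shimura surfaces of \cite{HT}.

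As in \cite{Z}, we recover a representation from its Whittaker coefficients. We take these coefficients on the stack of vector bundles on the Fargues--Fontaine curve, where the first one lives on the unstable bundle $\cO(1)\oplus\cO\oplus\cO(-1)$. The plan follows the mirabolic construction of Drinfeld and Laumon \cite{La,FGV} and Lysenko's geometric Rankin--Selberg method \cite{Ly}. That Shimura varieties should produce Hecke eigensheaves is an idea of Fargues \cite{F}. The use of a Kirillov model to prove local-global compatibility goes back to Colmez and Wang \cite{CW} for $\GL_2(\Qp)$, and the action of a perfectoid disc on an Igusa variety was exploited by Howe \cite{Ho}. Operators made from cohomological correspondences on mirabolic stacks occur over function fields in \cite{LW}.

\subsection{Notations}

Let $p\geq 11$, let $k$ be a finite field of characteristic $p$, and put $G=\GL_3(\Qp)$ and $\Gamma=\Gal(\overline{\Qp}/\Qp)$.

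Let $F$ be a CM field containing an imaginary quadratic field in which $p$ splits, and let $v$ be a place with $F_v=\Qp$. Let $\mathbf{G}$ be a unitary similitude group as in \cite[I.7]{HT} and \cite[2.1]{JL}, with $n=3$, whose division algebra splits at $v$. Thus $\mathbf{G}(\Qp)=\Qp^\times\times G\times G^v$. We fix a neat level away from $p$, the level $\Zp^\times$ in $\Qp^\times$ and a principal congruence level in $G^v$. For compact open $K\subset G$ we obtain a projective Shimura surface $\Sh_K$ over $F$.

The Hecke algebra is the $k$-algebra generated by the spherical operators at almost all primes and by the element $\zeta=p$ of the factor $\Qp^\times$. For a maximal ideal $\m$ with residue field $k$ put $H=\varinjlim_KH^2(\Sh_{K,\overline F},k)_\m$, and let $\TT$ be the completed Hecke algebra acting faithfully on $H$. We call all these choices a \emph{global datum} if the following hold.
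\begin{enumerate}[(H1)]
\item $H\neq0$, and $H^i(\Sh_{K,\overline F},k)_\m=0$ for all $K$ and all $i\neq2$.
\item $\TT$ is noetherian, and $H\cong r\otimes_\TT\Pi$ for a continuous $r\colon\Gal(\overline F/F)\to\GL_3(\TT)$ and a $\TT[G]$-module $\Pi$.
\end{enumerate}
These are the usual properties of a generic non-Eisenstein ideal. Indeed, (H1) holds if the residual representation $\overline r$ is decomposed generic at an auxiliary prime \cite{CS}. If $\overline r$ is also absolutely irreducible, then (H2) follows from the description of the rational cohomology \cite{Ko,Ro} by the argument of \cite[\S5]{S3}; compare \cite[Props.\ 2.9, 2.10]{Liu}.

A global datum gives a nonzero admissible representation of $G$,
\[
\pi_\m:=\Pi[\m],\qquad\text{so that}\quad H[\m]=\overline r\otimes_k\pi_\m .
\]
Its \emph{local parameter} is the restriction of $\overline r$ to $\Gamma=\Gal(\overline{F_v}/F_v)$, twisted by the unramified character sending Frobenius to $\zeta^{\pm1}$. The sign depends only on conventions and is fixed in section \ref{igusa}. Throughout, $\rb\colon\Gamma\to\GL_3(k)$ is absolutely irreducible.

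\subsection{Description of the results}

\begin{thma}\label{A}
Suppose that $\rb$ is the local parameter of some global datum. Then there is an admissible smooth representation $\pi(\rb)$ of $\GL_3(\Qp)$ over $k$ such that every global datum with local parameter $\rb$ satisfies
\[
\pi_\m\cong\pi(\rb)^{\oplus d}\qquad\text{for some }d\geq1 .
\]
\end{thma}

No genericity of $\rb$ and no minimality of the level is needed. In particular the socle, the irreducible subquotients, and the images of $\pi_\m$ under the functors of \cite{B} and \cite{Z} depend only on $\rb$, up to the multiplicity $d$. We do not treat reducible $\rb$, and we do not prove that $\pi(\rb)$ is irreducible.

Section \ref{sheaves} contains computations with sheaves of $\cO^+/\varpi$-modules. In section \ref{hecke} we study the standard Hecke operator $T$ on the stack $\Bun$ of rank three bundles, and its variant $T'$ on the stack of bundles with a nonzero map to $\cO(2)$. We show that $T'$ is faithful in degree $e$ when $9-e$ is prime to $p$. In degree $9$ there is a Whittaker sheaf $\cP$, which $T'$ kills. This leads to a local substitute for multiplicity one.

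\begin{thma}\label{Bthm}
Let $\cK_1,\cK_2$ be complexes in degree $e=0$ such that $T'^9\cK_i\cong\cP\boxtimes\rb^{\boxtimes9}\otimes n_i$, compatibly with permutations of the nine legs. Then every map $n_1\to n_2$ of multiplicity complexes lifts to a map $\cK_1\to\cK_2$, uniquely modulo a nilpotent ideal.
\end{thma}

A global datum gives a sheaf $\cF$ on $\Bun$ such that the stalk of $T\cF$ at the trivial bundle is the cohomology of the Shimura surface. The other stalks have no such interpretation. We determine them in section \ref{eigen}.

\begin{thma}\label{Cthm}
For a global datum with local parameter $\rb$, the complex $T\cF$ is lisse in its leg, and all its Galois constituents are isomorphic to $\rb$. It is supported at $\cO^3$, where it lies in degree $2$, and at $\cO(1)\oplus\cO\oplus\cO(-1)$, where it lies in degree $3$ and is nondegenerate.
\end{thma}

In section \ref{locality} we apply Theorem \ref{Bthm} to complexes coming from two unrelated global data. The resulting maps are $G$-equivariant because the space of maps $\cO^3\to\cO(2)$ carries only constant functions.

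\section{Sheaves of $\cO^+/\varpi$-modules}\label{sheaves}

\subsection{The formalism}

Let $C\supset k$ be a complete algebraically closed nonarchimedean field with pseudouniformizer $\varpi$, and put $\Lambda=\cO_C/\varpi$. A \emph{module} is an almost $\Lambda$-module. The endomorphisms of the module $\Lambda$ form a commutative local ring $\Lambda_*$. All v-stacks lie over $*=\Spd C$. We put $\cR=\cO^+/\varpi$ and write $D(Z)$ for the category of discrete objects in Mann's category of solid almost $\cR$-modules on $Z$. A \emph{complex} is a bounded object and a \emph{sheaf} is an object in degree $0$. A representation of a group object is a sheaf on its classifying stack. We use the following facts; see \cite[\S\S1.2, 3.3, 3.4, 3.10]{M} and \cite{HM,Zav}.

\begin{enumerate}[(S1)]
\item The categories $D(Z)$ satisfy v-descent and pullbacks are exact. An object vanishes if its stalks at geometric points vanish. When using this we enlarge $C$ without comment. Representations of a locally profinite group are its smooth representations on modules.

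\item For composites of proper maps of finite dimension and partially proper open immersions there is a functor $f_!$, equal to $f_*$ if $f$ is proper. It commutes with colimits and satisfies base change, the projection formula and excision. On complexes, base change also holds for $f_*$ whenever $f$ is qcqs.

\item By Kummer theory, a line bundle on an untilt of $Z$ has a class $c_1\in H^2(Z,\cR(1))$. A section with zero locus $i\colon Z_0\to Z$ refines it to a map $i_*\cR\to\cR(1)[2]$. For a $\PP^d$-bundle $f$ the projective bundle formula holds, which defines Chern classes, and $f^!=f^*(d)[2d]$. The unit $1\to f^!f_*$ is given by the class of the diagonal. Hence the composite
\begin{equation}\label{euler}
\cK\to f^*f_*\cK(d)[2d]\to\cK(d)[2d]
\end{equation}
is multiplication by $c_d$ of the relative tangent bundle $\mathcal T_f$.

\item Let $V\cong\Qp^d$. The homology $H_*(V,-)$ is $f_![d]$ for $f\colon */V\to*$, so it commutes with the operations in (S2). The same holds for local systems of such groups. Explicitly,
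\[
H_*(V,M)=\varinjlim_jR\Gamma(p^{-j}\Zp^d,M)[d],
\]
with corestriction as transition maps. If $V$ acts trivially on the cohomology of $M$, then $H_*(V,M)=M$. Iterating, we obtain the homology of unipotent $p$-adic groups.
\end{enumerate}

For bundles on the Fargues--Fontaine curve we refer to \cite[II, III]{FS}. We write $B(\cV)$ for the Banach--Colmez space of sections of $\cV$, and put $B_\nu=B(\cO(\nu))$. The space $B_1$ is the perfectoid open unit disc with a coordinate $u$, and $\psi=1+u$ is a character $B_1\to\cR^\times$. For $t\in B_1$ let $\psi_t$ be the character $b\mapsto\psi(bt)$ of $\Qp$. Put $B_1^\circ=B_1\setminus0$.

\subsection{The space of legs}

Let $X=\mathrm{Div}^1_C=B_1^\circ/\Qp^\times$. It is proper, and there is a natural proper map $\lambda\colon X\to*/\Gamma$. Put $E=\Fp(\!(u^{1/p^\infty})\!)$, so that $B_1^\circ=\Spd E\times\Spd C$.

\begin{lem}\label{legs}
\begin{enumerate}[$(i)$]
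\item $R\Gamma_c(B_1,\cR)=(E/\cO_E)\otimes\Lambda[-1]$.
\item The functor $L\mapsto R\Gamma_c(B_1^\circ,\lambda^*L)[1]$ on representations of $\Gamma$ takes values in degree $0$ and is faithful.
\item $\lambda_*\cR=\cR$. Hence $\lambda^*\colon D(Z\times*/\Gamma)\to D(Z\times X)$ is fully faithful for every $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
The perfected projective line has cohomology $\Lambda$, and the complement of $B_1$ in it has cohomology $\Lambda[u^{-1/p^\infty}]$. Excision gives $(i)$. Removing the origin as well, we obtain
\[
R\Gamma_c(\Spd E'\times\Spd C,\cR)=(E'/\m_{E'})\otimes_{\Fp}\Lambda[-1]
\]
for each finite extension $E'/E$, since the space is a disjoint union of punctured discs. This is functorial in $E'$: it comes from viewing elements of $E'\otimes\m_C$ as sections of $\cO^+$ near the outer boundary. Now $(ii)$ follows from Hilbert's Theorem 90 and almost purity for $E$.

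The fibre of $\lambda$ is the limit of the proper spaces $(\Spd E'/\varphi^{\mathbb Z})\times\Spd C$. Its cohomology is therefore the fibre of $\varphi-1$ on $\varinjlim E'/\m_{E'}$, tensored with $\Lambda$. This fibre is $\Fp$, because $\varphi-1$ is bijective on $\m_{E'}$.
\end{proof}

Objects in the image of $\lambda^*$ are called \emph{lisse} along $X$, and we omit $\lambda^*$ from the notation. An object is lisse if and only if the cone of $\lambda^*\lambda_*\to1$ vanishes on it. This cone commutes with colimits and with the operations of (S2) and (S4) in the variable $Z$.

The completion of $k[\![\Gamma]\!]$ at the kernel of $\rb$ has the form $M_3(A)$, for a possibly noncommutative local ring $A$ with residue field $k$. A lisse complex has \emph{type} $\rb$ if $k[\![\Gamma]\!]$ acts on its cohomology sheaves through $M_3(A)$. This says that all constituents are $\rb$. The condition can be checked on stalks and is stable under extensions. So it too is preserved by the operations in the variable $Z$.

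Let $\eta\in H^2(X,\cR(1))=H^2(\Gamma,\mu_p)\otimes\Lambda$ be the Chern class of $x\mapsto\cO(1)|_x$. This line bundle is obtained from the $\mathbb Z$-torsor $\Spd\Qp\times\Spd C\to X$ and the scalar $p^{\pm1}$. So $\eta$ is the cup product of a nonzero unramified class with the Kummer class of $p$. By local class field theory it is a generator. We normalize the trace by $\int_X\eta=1$. Then $\int_Xc_1(\cE|_x)=\deg\cE$ for every bundle $\cE$.

\begin{lem}\label{hartogs}
Let $U\subset X$ be open and $z\in U(C)$. Let $\cK$ be a sheaf on $U$ which near $z$ is a successive extension of sheaves $\rb\otimes M$, for modules $M$. Then every map of sheaves $\cK'\to\cK$ over $U\setminus z$, with $\cK'$ a sheaf on $U$, extends uniquely to $U$.
\end{lem}
\begin{proof}
We first show that $f\colon X\to*$ satisfies $f^!=f^*(1)[2]$; compare \cite[Thm.\ 1.2.1(vi)]{ALM}. By the trace-cycle criterion of \cite{Zav}, it suffices to give a trace and a class of the diagonal satisfying the two triangle identities. The diagonal is the zero locus of the canonical section of $\cO(y)|_x$, so (S3) gives its class. The integral of this class over $x$ is $\deg\cO(y)=1$, which is the first identity. The composite in the second identity is then an idempotent of $\End(\cR(1))=\Lambda_*$. It is nonzero because the trace is nonzero, so it equals $1$.

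For the inclusion $i$ of $z$ we have $i^!f^!=1$. Hence $i^!(\rb\otimes M)$ and $i^!\cK$ lie in degree $2$. Thus $\Ext^j(i_*i^*\cK',\cK)=0$ for $j\leq1$, and we conclude by excision.
\end{proof}

\subsection{Representations of Banach--Colmez spaces}

For a module $M$ we have
\begin{equation}\label{amice}
H^0(B_1^d,M\otimes\cR)=\varprojlim_jM[\Qp^d/p^j\Zp^d],
\end{equation}
where $a\in\Qp^d$ corresponds to the function $t\mapsto\psi(a\cdot t)$. We check this for $d=1$, the general case being the same. The sections over the disc $|u|\leq|\tau|$ are $\bigoplus_iM(u/\tau)^i$, with $i\in\mathbb Z[1/p]_{\geq0}$. Let $M_{\tau,j}$ be the quotient by the terms with $i\geq p^j$. Restriction to a smaller disc kills all terms with large $i$, so the left side of \eqref{amice} is $\varprojlim_{\tau,j}M_{\tau,j}$. The map from $M[\Qp/p^j\Zp]=M[u^{1/p^\infty}]/u^{p^j}$ to $M_{\tau,j}$ has kernel and cokernel killed by $\tau^{p^j}$. Now let $|\tau|\to1$.

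\begin{lem}\label{disc}
\begin{enumerate}[$(i)$]
\item Representations $M$ of $B_1^d$ are equivalent to sheaves of modules on $\Qp^d$. The group acts on the stalk $M_a$ through $t\mapsto\psi(a\cdot t)$.
\item Let $d=1$, let $t\in B_1^\circ(C)$, and let $b\in\Qp$ act on $M$ through $bt$. Then $H_*(\Qp,M\otimes\psi_{t'}^{-1})$ is $M_a$ if $t'=at$, and is zero if $t'\notin\Qp t$.
\item For a complex $M$ of representations of $\Qp^d$ we have, as complexes on $B_1^\circ\ni t$,
\[
R\Gamma_c(B_1^d/\Qp^dt,M)_a\cong H_*(\Qp^d,M\otimes\psi_{at}^{-1})[-2d].
\]
\end{enumerate}
\end{lem}
In $(iii)$ and below, the stalks at $a$ of complexes and of families are defined by the homology in $(ii)$, for a fixed auxiliary $t=t_0$. These functors are exact and jointly conservative.
\begin{proof}
By \eqref{amice}, a coaction on $M$ is a compatible system of gradings by the groups $\Qp^d/p^j\Zp^d$. This makes $M$ the module of compactly supported sections of a sheaf, and conversely. So $(i)$ holds.

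We may check $(ii)$ on each stalk. There the group acts by a character $\psi_{t''}$. If $t''\neq0$, the homology is killed by all $\psi_{t''}(b)-1$, and these elements generate the maximal ideal. If $t''=0$, use (S4).

For $(iii)$, (S4) gives $R\Gamma_c(B_1^d/\Qp^dt,M)=H_*(\Qp^d,R\Gamma_c(B_1^d,\cR)\otimes M)[-d]$. Taking $M=\Lambda$ and using $B_1/\Qp t=\mathbb A^1$, we find $R\Gamma_c(B_1^d,\cR)_0=\Lambda[-d]$. Multiplication by characters identifies the other stalks with this one. The claim follows from $(i)$.
\end{proof}

\begin{lem}\label{liouville}
Let $\cV$ be a direct sum of copies of $\cO(2)$, $\cO(3)$ and $\cO(3/2)$.
\begin{enumerate}[$(i)$]
\item $H^0(B(\cV),M\otimes\cR)=M$ for every module $M$, and the same holds on $\mathbb A^1$. In particular all representations of these groups are trivial.
\item Let $\cV_0\subset\cV$ have positive slopes and contain $\cV(-x)$ for some $x\in X(C)$. Let $M$ be a complex on $*/B(\cV_0)$. If $H_*(V,M)=0$ for some finite-dimensional $\Qp$-subspace $V\subset H^0(\cV_0)$, then $R\Gamma_c(B(\cV)/B(\cV_0),M)=0$.
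\end{enumerate}
\end{lem}
\begin{proof}
$(i)$ The bundle $\cV$ is an extension of a sum of skyscraper sheaves of length one by a power of $\cO(1)$. Each of these skyscrapers is a quotient $\cO(1)/\cO$, and $\Ext^1(\cO(1),\cO(1))=0$. So there is an exact sequence $0\to\cO^{d'}\to\cO(1)^d\to\cV\to0$, and $B(\cV)=B_1^d/\Qp^{d'}$. By \eqref{amice}, a section on $B(\cV)$ is a measure on $\Qp^d$ killed by the functions $a\mapsto\psi(a\cdot t)-1$ for $t\in\Qp^{d'}$. If $a\neq0$ then $a\cdot t\neq0$ for some such $t$, since $\Hom(\cV,\cO(1))=0$. Then $|\psi(p^{-j}a'\cdot t)-1|\to1$ uniformly for $a'$ near $a$. So the measure is supported at $0$ and the section is constant. Finally, $\mathbb A^1$ is a quotient of $B_2$.

$(ii)$ Let $I$ be the complex in question. The group $B(\cV)$ is commutative, so $H_*(V,I)=R\Gamma_c(B(\cV)/B(\cV_0),H_*(V,M))=0$. But $H_*(V,I)=I$ by $(i)$.
\end{proof}

Put $\cW=\cO(1)\oplus\cO\oplus\cO(-1)$. The unipotent radical of $\Aut(\cW)$ is a central extension of $B_1^2$ by $B_2$. By the two lemmas its representations are sheaves on $\Qp^2$. We write their stalks as $M_{(a,b)}$, where $a$ and $b$ belong to the matrix entries $(1,2)$ and $(2,3)$. For complexes and families we define these stalks by the twisted homology of the Heisenberg subgroup with entries in $\Qp t_0$, $\Qp t_0$ and $\Qp t_0^2$.

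Call $M$ \emph{nondegenerate} if $M_{(a,b)}=0$ whenever $ab=0$. Let $\cP=C_c^\infty((\Qp^\times)^2,\Lambda)$ be the tautological nondegenerate representation of $\Aut(\cW)$, with trivial action of the centre. Let $\Aut'(\cW)$ be the stabilizer of the projection $\cW\to\cO(-1)$. Its diagonal torus acts simply transitively on $(\Qp^\times)^2$. Hence for every nondegenerate representation $M$ there is a natural isomorphism
\begin{equation}\label{mackey}
M\cong\cP\otimes M_{(1,1)}\qquad\text{of representations of }\Aut'(\cW).
\end{equation}

\section{Hecke operators and a transfer map}\label{hecke}

Let $\Bun$ be the stack of rank three bundles. Consider the stack of pairs $(x,\cE\subset\cE')$ with $x\in X$ and $\cE'/\cE$ a line bundle on the divisor $x$. Let $q$ and $q'$ send such a pair to $\cE$ and to $(\cE',x)$. We put
\[
T=q'_*q^*\colon D(\Bun)\to D(\Bun\times X).
\]
We use the same letter in the presence of parameters, and write $T_x$ for the restriction to a point $x$. The stalk $(T_x\cK)(\cE')$ is the cohomology of $\cK$ on the plane of modifications $\cE\subset\cE'$.

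We shall cut this plane into \emph{cells}. Suppose that $\cE'=\cA\oplus\cA'$, that $\cA_0\subset\cA$ has colength one at $x$, and that $\cA'^\vee\otimes\cA_0$ has nonnegative slopes. Then the $\cE$ with $\cE\cap\cA=\cA_0$ form the orbit of $\cA_0\oplus\cA'$, which is the affine space
\[
B(\cA'^\vee\otimes\cA)/B(\cA'^\vee\otimes\cA_0).
\]

\subsection{Permuting the legs}

\begin{lem}\label{swap}
There is a natural isomorphism $s$ between $T^2$ and its pullback along the exchange of the factors of $X^2$. Off the diagonal it is the evident commutation of modifications at distinct points.
\end{lem}
\begin{proof}
Let $Z$ classify $(x_1,x_2,\cE\subset\cE'')$ such that the determinant of the inclusion has divisor $x_1+x_2$. Let $f_i\colon Z_i\to Z$ classify the intermediate $\cE'$ with $\cE'/\cE$ supported at $x_i$. We must identify $f_{1*}\cR$ with $f_{2*}\cR$.

Both maps are isomorphisms over the open part $j$ where $\cE''/\cE$ is cyclic, and $\PP^1$-bundles over its complement. On $Z_1$ take the line bundle $\cE'/\cE$, and on $Z_2$ take $(\cE''/\cE')(-x_2)$. Both live on the divisor $x_1$ and have degree $\pm1$ on the fibres. Over the open part both equal $(\cE''/\cE)(-x_2)|_{x_1}$. Put $Q=\cR\oplus\cR(-1)[-2]$. The classes $1$ and $c_1$ give maps $Q\to f_{i*}\cR$ which agree on the open part and are isomorphisms on the complement. So both $f_{i*}\cR$ are the pushout of $j_!\cR\leftarrow j_!Q\to Q$.
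\end{proof}

We obtain isomorphisms $s_1,\dots,s_{d-1}$ on $T^d$. Suppose that all legs are placed at one point $x\in X(C)$, and let $h_i$ be the Chern class of the $i$th quotient in a chain of modifications. By construction, $s_i$ fixes $1$, sends $h_i$ to $h_{i+1}$, and is linear over the $h_j$ with $j\neq i,i+1$.

Now let $\cK$ be a complex such that $T\cK$ is lisse of type $\rb$. By Lemma \ref{swap}, $T^d\cK$ is lisse of type $\rb$ in each leg. The $s_i$ satisfy the Coxeter relations on its stalk cohomology, since a map of lisse sheaves is determined at a point with distinct legs. By Morita equivalence we can write
\[
H^j(T^d\cK)(\cE)=(k^3)^{\otimes d}\otimes_km^j_d(\cE).
\]
Here $m^j_d(\cE)$ has $d$ commuting actions of $A$ and an action of $S_d$ permuting them. The group $S_d$ acts diagonally on the right side.

\begin{pro}\label{wedge}
Let $d\geq4$. Then $S_d$ acts trivially on $m^j_d(\cE)$, so the $d$ actions of $A$ coincide. Moreover $m^{j+6}_d(\cE(1))\cong m^j_{d-3}(\cE)$, compatibly with $A$, $\Aut(\cE)$ and $\End(\cK)$.
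\end{pro}
\begin{proof}
We place all legs at one point $x$ and fix the top bundle $\cE$.

\emph{Step 1: the third exterior power.} Let $K$ be the kernel of $T_x^3$, that is, the direct image of $\cR$ from the space of chains to the space of $\cE_0\subset\cE$ of colength three at $x$. The fibres are a point, or two projective lines meeting in a point, or, for $\cE_0=\cE(-x)$, the flag variety of $\GL_3$. Their cohomology is generated by $h_1,h_2,h_3$, whose sum is zero. So $s_1,s_2$ act on it by the usual permutations, and the sign character occurs only as $H^6$ of the flag variety.

Choose a word in $s_1,s_2$ for each element of $S_3$, and let $\alpha\in\End(K)$ be the resulting signed average. Let $\beta\colon K\to H^6(K)[-6]$ be the truncation. Then $\beta\alpha=\beta$, and $\alpha$ is nilpotent on $\tau^{<6}K$ because it kills the cohomology sheaves. So a power of $\alpha$ equals $\gamma\beta$ for some $\gamma$ with $\beta\gamma=1$. On $M=H^j(T_x^d\cK)(\cE)$ the operator $\alpha$, applied to the three top steps, is the antisymmetrizing idempotent. Hence $\alpha=\gamma\beta$ on $M$, and $\beta$ identifies $\alpha M$ with $H^{j-6}(T_x^{d-3}\cK)(\cE(-x))$.

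\emph{Step 2: the fourth exterior power.} Let $S_4$ permute the four top steps, and let $s$ be its simple reflection outside $S_3$. The map $\beta s\gamma$ is an endomorphism of the shifted constant sheaf on the plane of modifications of $\cE(-x)$. So it is a scalar $c\in\Lambda_*$, and $\alpha s\alpha=c\alpha$ on $M$.

The irreducible representations of $S_4$ not killed by $\alpha$ are the sign, where $\alpha s\alpha=-\alpha$, and the one of shape $(2,1,1)$, where $\alpha s\alpha=\alpha/3$. The space $(k^3)^{\otimes4}$ contains every irreducible representation except the sign. If $M\neq0$, it follows that $(2,1,1)$ occurs in $M$. Then $c-1/3$ is not a unit, so $c+1$ is a unit, and the sign does not occur in $M$. But any nontrivial irreducible representation in $m^j_d(\cE)$ would produce the sign in $M$. So $S_4$ acts trivially on $m^j_d(\cE)$, and so does its normal closure $S_d$. The last assertion now follows from Step 1, as $\wedge^3k^3=k$.
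\end{proof}

\subsection{An Euler number}

Let $\Bun'_e$ be the stack of pairs $(\cE,\xi)$, where $\deg\cE=e$ and $\xi\colon\cE\to\cO(2)$ is nonzero over every geometric point. Restricting $\xi$ from $\cE'$ to $\cE$, we obtain as before
\[
T'=q'_*q^*\colon D(\Bun'_e)\to D(\Bun'_{e+1}\times X).
\]
On pullbacks from $\Bun$ this agrees with $T$. The map $q'$ is a $\PP^2$-bundle and $q$ is proper. So $T'$ has the right adjoint $T^\dagger=q_*q'^*(2)[4]$, and likewise $T'_x$ has a right adjoint $T_x^\dagger$.

The locus $\cE\cong\cW(3)$ in $\Bun'_9$ is $*/\Aut'(\cW)$. We view $\cP$ as a sheaf on $\Bun'_9$ by extension by zero. Note that $\xi$ is surjective on its support.

\begin{lem}\label{vacuum}
We have $T'\cP=0$.
\end{lem}
\begin{proof}
Twist by $\cO(-3)$. A bundle $\cE'\supset\cW$ of degree one with a nonzero map to $\cO(-1)$ is $\cO(2)\oplus\cO\oplus\cO(-1)$ or $\cO(1)^2\oplus\cO(-1)$.

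In the first case the modifications isomorphic to $\cW$ form the cell with $\cA=\cO(2)$, namely $(B_2\times B_3)/(B_1\times B_2)$. In the second case they form a family of cells with $\cA=\cO(1)^2$ and $\cA_0\cong\cO(1)\oplus\cO$, each of the form $B_2^2/(B_2\times B_1)$. In both cases the factor $B_1$ is a simple root subgroup of $\Aut(\cW)$. Since $\cP$ is nondegenerate, its homology under a line in this $B_1$ vanishes. Lemma \ref{liouville}$(ii)$ applies to each cell.
\end{proof}

\begin{pro}\label{transfer}
We have $c_1(\cO(x)|_x)=-\eta$. If $p\nmid9-e$, then the unit $1\to T^\dagger T'$ on $D(\Bun'_e)$ has a natural retraction, also in the presence of parameters.
\end{pro}
\begin{proof}
Write $c_1(\cO(x)|_x)=\nu\eta$. Over $(\cE,\xi)$, the pairs $(x,\cE'\supset\cE)$ form the $\PP^2$-bundle $P\to X$ of lines $\ell_0\subset\cE|_x$, where $\ell_0=(\cE'/\cE)(-x)$. The fibre of $q$ is the locus where $\xi$ extends to $\cE'$. It is the zero locus of $\xi|_{\ell_0}$. So (S3) and the traces of $P\to X$ and of $X$ give a map $q_*\cR(2)[4]\to\cR$. Consider
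\[
\cK\to T^\dagger T'\cK=q_*q'^*q'_*q^*\cK(2)[4]\to q_*q^*\cK(2)[4]\to\cK .
\]
Put $h=-c_1(\ell_0)$. By \eqref{euler}, this composite is multiplication by the function $\int_P(h+2\eta)\,c_2(\mathcal T_{q'})$, which we evaluate at a geometric point. We have $\mathcal T_{q'}=\Hom(\cE|_x/\ell_0,\ell_0(x))$, so
\[
c_2(\mathcal T_{q'})=3h^2+(2e-3\nu)h\eta,\qquad\int_Ph^2\eta=1,\qquad\int_Ph^3=-e .
\]
The composite is therefore multiplication by $6-e-3\nu$. For $e=9$ it kills $\cP$, by Lemma \ref{vacuum}. Hence $\nu=-1$, and in general the number is $9-e$.
\end{proof}

Since $p\geq11$, this applies for $0\leq e\leq8$. Thus for $\cK_1,\cK_2\in D(\Bun'_0)$ we obtain a \emph{transfer}
\[
\Tr\colon\Hom(T'^9\cK_1,T'^9\cK_2)\to\Hom(\cK_1,\cK_2).
\]
It is natural in $\cK_1$ and $\cK_2$ and satisfies $\Tr(T'^9\phi)=\phi$. In particular $T'^9$ is faithful.

\subsection{Lifting maps of Whittaker coefficients}

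\begin{lem}\label{counit}
Let $x\in X(C)$. Let $\cB$ be a complex on $\Bun'_e$ which is killed by $T'_x$ and vanishes where $\xi|_x=0$. Then the counit $T'_xT^\dagger_x\cB\to\cB$ is an isomorphism.
\end{lem}
\begin{proof}
Fix a point $(\cE_1,\xi)$ and let $M$ be the stalk of $\cB$ there. Let $Z_1$ be the space of $\cE_1\supset\cE\subset\cE_2$ with $\xi$ regular on $\cE_2$. Let $Z_2$ be the space of $\cE_1\subset\cE'\supset\cE_2$ with $\xi$ regular on $\cE'$. Pull back $\cB$ through $(\cE_2,\xi)$. The stalk we want is $R\Gamma(Z_1,\cB)[4]$, while $R\Gamma(Z_2,\cB)=0$ because $T'_x\cB=0$.

Both $Z_i$ map properly onto the same space of bundles $\cE_2$, and isomorphically over the part $Z^\circ$ where $\cE_2\neq\cE_1$. The remaining fibre of $Z_1$ is $\PP^2$. That of $Z_2$ is $\PP^d$, where $d=1$ if $\xi|_x\neq0$ and $d=2$ otherwise. The line bundles $\cE_1/\cE$ and $\cE'/\cE_2$ agree on $Z^\circ$ and have degree $\pm1$ on these fibres. Call their class $h$. So the two boundary maps to $R\Gamma_c(Z^\circ,\cB)[1]$ agree on $Mh^j$ for $j\leq d$. The vanishing on $Z_2$ says that this map is an isomorphism on $\bigoplus_{j\leq d}Mh^j$.

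If $d=1$, it follows that $R\Gamma(Z_1,\cB)\to Mh^2$ is an isomorphism, and this map is the counit. If $d=2$, both sides of the counit vanish.
\end{proof}

Call a complex $\cK$ on $\Bun'_0$ \emph{split with multiplicity} $n$, where $n$ is a complex of modules, if it comes with an isomorphism
\[
T'^9\cK\cong\cP\boxtimes\rb^{\boxtimes9}\otimes n
\]
under which the $s_i$ permute the factors $\rb$. The same definition applies to bounded above objects. If $\cK$ is split with multiplicity $n$, then $\cK\otimes n'$ is split with multiplicity $n\otimes n'$; tensor products are derived. Fix distinct points $x_1,\dots,x_9\in X(C)$ and put $w=T'_{x_9}\cdots T'_{x_1}$. The precise form of Theorem \ref{Bthm} is as follows.

\begin{thm}\label{lift}
Let $\cK_1,\cK_2$ be split with multiplicities $n_1,n_2$. For each $\mu\colon n_1\to n_2$ there is $\phi\colon\cK_1\to\cK_2$ with $w(\phi)=1\otimes\mu$. The maps between split objects that are killed by $w$ form a nilpotent ideal.
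\end{thm}
\begin{proof}
The proof of Lemma \ref{counit} did not use boundedness, so we may apply it to these objects. Put $\cB=w\cK_2$ and $\cM=T^\dagger_{x_1}\cdots T^\dagger_{x_9}\cB$. By Lemma \ref{vacuum} we have $T'\cB=0$. Modifications at distinct points commute, and those away from $x_i$ do not change $\xi|_{x_i}$. So Lemma \ref{counit} applies at $x_i$ to every object obtained from $\cB$ by operators $T^\dagger_{x_j}$ with $j\neq i$.

This has two consequences. First, the counit $\epsilon\colon w\cM\to\cB$ is an isomorphism. Second, $T'\cM$ is supported over $\{x_1,\dots,x_9\}$, and its fibre at $x_i$ is obtained from $\cM$ by omitting $T^\dagger_{x_i}$. By induction, $T'^9\cM$ is supported over the finite set of permutations of $(x_1,\dots,x_9)$.

Let $\iota\colon\cK_2\to\cM$ be the unit, and let $\beta\colon\cK_1\to\cM$ be adjoint to $1\otimes\mu\colon w\cK_1\to\cB$. We claim that
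\[
T'^9\beta=T'^9\iota\circ(1\otimes\mu).
\]
Given the support of the target, it suffices to check this at each permutation of $(x_1,\dots,x_9)$. At the trivial permutation it holds after composing with the isomorphism $\epsilon$. It holds at the others because both sides commute with the $s_i$. Put $\phi=\Tr(1\otimes\mu)$. Naturality of the transfer gives $\beta=\iota\phi$, so $w(\phi)=\epsilon\circ w(\beta)=1\otimes\mu$.

Finally, Lemma \ref{legs} and the K\"unneth formula give
\[
\Hom(T'^9\cK_1,T'^9\cK_2)=\bigoplus_{j=0}^{18}H^j(\Gamma^9,\End(\rb^{\boxtimes9}))\otimes_k\Ext^{-j}(\cP\otimes n_1,\cP\otimes n_2).
\]
Composition respects the grading by $j$. Restriction to a point of $X^9$ kills exactly the terms with $j>0$. As $T'^9$ is faithful, a product of $19$ maps killed by $w$ is zero.
\end{proof}

\section{The eigensheaf attached to a Shimura surface}\label{eigen}

In this section we fix a global datum with local parameter $\rb$.

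\subsection{The Igusa sheaf}\label{igusa}

Let $\Sh_\infty$ be the limit of the diamonds $\Sh_K$, and let $\pi_{HT}\colon\Sh_\infty\to\PP^2$ be the Hodge--Tate period map. We view $\PP^2$ as the plane of modifications $\cE\subset\cO^3$. (With the opposite convention one dualizes, for all global data at once.) The bundles that occur are
\[
\cO(-1/3),\qquad\cO\oplus\cO(-1/2),\qquad\cO^2\oplus\cO(-1),
\]
and they form an open substack of $\Bun$. We use three geometric results.

\begin{enumerate}[(G1)]
\item A compact Shimura variety of Hodge type, at infinite level at $p$, is the fibre product over $\Bun_{\mathbf G}$ of its flag variety and an Igusa stack. This is equivariant for $\mathbf G(\Qp)$ and the Hecke operators. The absolute Frobenius of the Igusa stack is trivialized compatibly with that of $\Bun_{\mathbf G}$ \cite{DHKZ}.
\item The geometric fibres of $\pi_{HT}$ are affinoid perfectoid \cite[Ch.\ IV]{S2}, \cite[\S2]{CS}.
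\item Let $\mathbb A^2\subset\PP^2$ be the complement of a $\Qp$-rational line, with stabilizer $P$. Over a geometric point, $\pi_{HT}^{-1}(\mathbb A^2)/P(\Zp)$ is a perfectoid space \cite[\S3]{JL}. By conjugating and passing to pro-finite \'etale covers, the same holds for every compact subgroup of $P(\Qp)$.
\end{enumerate}

Impose on the Igusa stack our level structures in the factors $\Qp^\times$ and $G^v$. Push $\cR$ forward to the above open substack of $\Bun$, and extend by zero. By (G2) the result is a sheaf. Only finitely many maximal ideals of the Hecke algebra occur in the cohomology of the tower. Invert a Hecke operator that lies in all of them except $\m$, and call the resulting sheaf $\cF$.

By (G1), (H1), base change and the primitive comparison theorem \cite{S1}, the restriction of $T\cF$ to the locus of trivial bundles is
\begin{equation}\label{shimura}
T\cF|_{*/G\times X}=H\otimes_k\cR[-2].
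\end{equation}
This is lisse along $X$. The Hodge cocharacter also modifies the line bundle attached to the factor $\Qp^\times$, which we have forgotten. As a result, the action of $\Gamma$ in \eqref{shimura} is the natural one twisted by the unramified character sending Frobenius to $\zeta^{\pm1}$. This fixes the sign in the definition of the local parameter, and from now on $H$ carries the twisted action.

Choose Hecke operators $\theta_1,\dots,\theta_l$ generating the maximal ideal of $\TT$. They make $\cF$ a module over $S=k[\theta_1,\dots,\theta_l]$. Let $\widehat S$ be the completion at the origin. We have $\rb\not\cong\rb(1)$, by comparing determinants, so $H^2(\Gamma,\End\,\rb)=0$. Hence the twist of $r|_\Gamma$ lifts to some $\rho\colon\Gamma\to\GL_3(\widehat S)$. A representation $\rho\otimes_{\widehat S}M$, with $M$ torsion for the maximal ideal, is called \emph{$\rho$-typic}. This property passes to quotients, and $H$ has it.

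Put $\Kos=R\Hom_S(k,-)$. Resolving $M$ functorially by modules $\widehat S^\vee\otimes_kM'$, we see that
\begin{equation}\label{koszul}
\Kos(L\otimes_{\widehat S}M)\cong(L\otimes_{\widehat S}k)\otimes_k\Kos(M)
\end{equation}
for finite free $L$, compatibly with group actions on $L$ and $M$.

\begin{lem}\label{ordinary}
The representation $H$ is injective for every compact pro-$p$ subgroup of $G$. If $V$ is the unipotent radical of a maximal parabolic subgroup, then $H_*(V,H)=0$.
\end{lem}
\begin{proof}
The first claim follows from (H1) and the Hochschild--Serre spectral sequence. By (S4), $H_*(V,H)[-2]$ is then the localization of $H^{V_0}$ at the Hecke operator $U$ of a contracting central element of the Levi subgroup, where $V_0\subset V$ is a lattice. Suppose it is nonzero. Then $U$ has a nonzero eigenvalue on $H^K$ for some $K\supset V_0$ with an Iwahori factorization. By (H1), $H^K$ is the reduction of torsion-free integral cohomology. So an automorphic representation congruent to $\m$ is ordinary at $v$ for this parabolic subgroup. By local-global compatibility at $p$ its Galois representation is reducible on $\Gamma$, since the unit eigenvalue gives a weakly admissible subobject; see \cite[\S\S5, 6]{BD}. This contradicts the absolute irreducibility of $\rb$.
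\end{proof}

\subsection{Cuspidality}

Put $\sigma=\cF(\cO^2\oplus\cO(-1))$ and $\sigma'=\cF(\cO\oplus\cO(-1/2))$. The unipotent groups $B_1^2$ and $B_{1/2}$ act on them, respectively.

\begin{pro}\label{cusp1}
The stalk $\sigma_0$ of $\sigma$ at $0\in\Qp^2$ vanishes.
\end{pro}
\begin{proof}
Fix a leg $y$. Let $o\in\PP^2$ be the point $\cO^2\oplus\cO(-y)\subset\cO^3$, and let $V$ be the unipotent radical of its stabilizer. By Lemma \ref{disc} we have $H_*(V,\sigma)=\sigma_0$. By Lemma \ref{ordinary} and excision,
\[
H_*(V,R\Gamma_c(\PP^2\setminus o,\cF))=\sigma_0[-1].
\]
By (S4) it suffices to show that $R\Gamma(V_0,R\Gamma_c(\PP^2\setminus o,\cF))$ lies in degrees at most $2$ for every lattice $V_0\subset V$.

This complex is a localization of $R\Gamma(Y,j_!\cR)$, where $Y=\Sh_\infty/V_0$ and $j$ is the inclusion of the part over $\PP^2\setminus o$. The complements of two rational lines through $o$ cover $\PP^2\setminus o$, and $V$ stabilizes these lines. So this part of $Y$ is perfectoid, by (G3). Hence $j_!\cR$ has no higher direct images on the topological space $|Y|$: on the perfectoid part this is almost acyclicity, and on its complement, which is stable under generization, the sheaf is zero. The spectral space $|Y|$ has Krull dimension at most $2$, and thus cohomological dimension at most $2$ \cite{Sch}.
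\end{proof}

\begin{pro}\label{cusp2}
There is a $\Qp$-plane $V\subset B_{1/2}(C)$ with $H_*(V,\sigma')=0$.
\end{pro}
\begin{proof}
Write $\cO^3=\cO\oplus\cO^2$ and put $V=\Hom(\cO^2,\cO)$. The modifications $\cO\oplus\cA$ with $\cA\subset\cO^2$ form a line $L\subset\PP^2$, fixed pointwise by $V$. It is the zero locus of the section $\cO\to\ell=\cO^3/\cE$. By (S3), multiplication by $c_1(\ell)$ on $R\Gamma(L,\cF)$ factors through $R\Gamma(\PP^2,\cF)(1)[2]$. This holds over $X$, equivariantly for $V\rtimes\GL_2(\Qp)$.

Let $\mathcal Y$ be the stack of rank two modifications $(x,\cA\subset\cA')$ with $\cA'$ geometrically trivial. It is a $\PP^1$-bundle $f\colon\mathcal Y\to X\times*/\GL_2(\Qp)$, and $\cK=H_*(V,\cF|_L)$ is a complex on it. By Lemma \ref{ordinary}, $c_1(\ell)$ acts by zero on $f_*\cK$. By \eqref{euler}, the class $c_1(\ell)c_1(\mathcal T_f)$ acts by zero on $\cK$.

Every upper modification of $\cO(-1/2)$ of colength one is trivial. So the fibre $\mathcal Y_0$ of $\mathcal Y$ over $\cA=\cO(-1/2)$ is the full $\PP^1$-bundle over $X$ of lines $\ell_0\subset\cA|_x$. With $h=-c_1(\ell_0)$, Proposition \ref{transfer} gives $c_1(\ell)=-h-\eta$ and $c_1(\mathcal T_f)=-2h$ on $\mathcal Y_0$. Also $\int h^2=\int h\eta=1$. Hence
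\[
\int_{\mathcal Y_0}c_1(\ell)c_1(\mathcal T_f)=4 .
\]
It remains to show that $\cK$ is constant on $\mathcal Y_0$, for then $4$ kills its stalk.

On $\mathcal Y_0$ we have $\cK=H_*(\mathbb V,\sigma')$, where $\mathbb V=\Hom(\cA',\cO)\subset B_{1/2}$ is a varying plane. For each such plane $V$, the group $B_{1/2}$ acts on the cohomology of $H_*(V,\sigma')$ through $B_{1/2}/V=\mathbb A^1$. By Lemma \ref{liouville} it acts trivially. Fixing one $V$, we conclude that both maps
\[
H_*(\mathbb V,\sigma')\to H_*(\mathbb V\times V,\sigma')\leftarrow H_*(V,\sigma')
\]
are isomorphisms on stalks. So $\cK$ is constant.
\end{proof}

\begin{cor}\label{support}
The complex $T\cF$ is supported at $\cO^3$ and $\cW$.
\end{cor}
\begin{proof}
The only other upper modifications of bundles in the support of $\cF$ are $\cO(1)\oplus\cO(-1/2)$ and $\cO(1/2)\oplus\cO(-1)$. The sheaf $\cF$ vanishes on modifications containing the first summand. In the first case the remaining modifications form the cell $B_{3/2}/B_{1/2}$, with coefficients $\sigma'$. In the second they form a family of cells $B_{3/2}/B_1^2$, with coefficients $\sigma$. Apply Lemma \ref{liouville}$(ii)$ and the two propositions.
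\end{proof}

We record two more stalk computations. Pull the leg back to $t\in B_1^\circ$. Among the modifications of $\cW$, the sheaf $\cF$ lives on the cell with $\cA=\cO(1)$. This is the orbit of $\cO t\oplus\cO\oplus\cO(-1)$ under the unipotent radical of $\Aut(\cW)$. The stabilizer has entries $(1,2)$, $(2,3)$, $(1,3)$ in $\Qp t$, $B_1$, $B_1t$. Write the stalks of $\sigma$ as $\sigma_{(c,b)}$, with $c$ belonging to $(1,3)$ and $b$ to $(2,3)$. By Lemma \ref{liouville}$(ii)$, integration over $B_2/B_1t$ turns $\sigma$ into $\sigma|_{c=0}[-2]$. Lemma \ref{disc}$(iii)$ then gives, on $B_1^\circ\ni t$,
\begin{equation}\label{stalkW}
(T\cF)(\cW)_{(a,b)}\cong H_*(\Qp,\sigma_{(0,b)}\otimes\psi_{at}^{-1})[-4].
\end{equation}

Next let $\cE'=\cO(1)\oplus\cO^2$, with its action of $B_1^2\rtimes\GL_2(\Qp)$. Let $t_x$ be an equation of the leg $x$. The trivial modifications of $\cE'$ form an open cell. Those isomorphic to $\cW$ form the rational points of the complementary line. By Corollary \ref{support} we obtain a triangle
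\begin{equation}\label{stalk2}
R\Gamma_c(B_1^2/\Qp^2t_x,H)[-2]\to(T_xT_y\cF)(\cE')\to\Ind\big((T_y\cF)(\cW)\big).
\end{equation}
Here $\Ind$ is smooth induction from the Borel subgroup of $\GL_2(\Qp)$. Its unipotent radical $N_2=\Qp$ acts through $\Qp t_x$ in the entry $(2,3)$. At the point of $\PP^1(\Qp)$ given by a line in $\Qp^2$, the group $B_1^2$ acts through characters $a$ lying in that line. The triangle exists over $X^2\ni(x,y)$, and its middle term is symmetric by Lemma \ref{swap}.

\begin{pro}\label{nondeg}
The complex $(T\cF)(\cW)$ is nondegenerate.
\end{pro}
\begin{proof}
The stalks with $b=0$ vanish by \eqref{stalkW} and Proposition \ref{cusp1}. Fix a degree, and let $\kappa_y$ be the restriction to the axis $a=0$ of the cohomology of $(T_y\cF)(\cW)$ in this degree. Take the stalk of \eqref{stalk2} at $0\in\Qp^2$. The first term vanishes by Lemmas \ref{disc}$(iii)$ and \ref{ordinary}. So for $x\neq y$ the symmetry gives $\Ind\,\kappa_y\cong\Ind\,\kappa_x$, where $N_2$ acts on $\kappa_y$ through $t_x$ and on $\kappa_x$ through $t_y$.

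Let $b\neq0$ and take coinvariants for $(N_2,\psi_{bt_y})$. On the left, the open Bruhat cell is compactly induced from the trivial subgroup of $N_2$, so it has no coinvariants in characteristic $p$. The closed cell has none by Lemma \ref{disc}$(ii)$, as $bt_y\notin\Qp t_x$. On the right, the coinvariants surject onto $(\kappa_x)_b$. Hence $(\kappa_x)_b=0$.
\end{proof}

\subsection{The Hecke property}

Put $\cC=(T\cF)(\cW)_{(1,1)}$. It is a complex of $S$-modules on $X$.

\begin{thm}\label{heckeprop}
The complex $\cC$ is lisse, lies in degree $3$, and is $\rho$-typic.
\end{thm}
\begin{proof}
Fix $z\in X(C)$ with equation $t_z$. In \eqref{stalk2}, take the stalk at $(1,0)\in\Qp^2$ and apply $H_*(N_2,-\otimes\psi_{t_z}^{-1})$. By Lemma \ref{disc} we obtain an $S$-linear triangle on $X^2\ni(x,y)$,
\begin{equation}\label{main}
W\to\cH\to\delta_z\boxtimes\cC ,
\end{equation}
where $\delta_z$ is the skyscraper sheaf at $z$. The complex $\cH$ is symmetric in $x$ and $y$. The complex $W$ is obtained from \eqref{shimura} by operations that do not involve $y$. For fixed $x$ it is
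\[
W(x,-)=H_*(N,H\otimes\chi)[-6],
\]
where $N\subset G$ is a maximal unipotent subgroup and $\chi\colon N\to\Lambda^\times$ is a smooth character depending on $x$ and $z$. By Lemma \ref{ordinary} only $H_3$ survives. So $W(x,-)$ is lisse, lies in degree $3$, and is $\rho$-typic. Fix $x_0\neq z$.

\emph{Step 1: $\cC$ is torsion.} Inverting $\theta_i$ kills $W$. So $\delta_z\boxtimes\cC[1/\theta_i]$ is symmetric, and $\cC[1/\theta_i]$ is supported at $z$. Since $z$ is arbitrary, it vanishes. Thus $\cC$ is a filtered colimit of successive extensions of $\Kos(\cC)$.

\emph{Step 2: $\cC$ is lisse.} Apply $\Kos$ to \eqref{main}. By \eqref{koszul} we have $\Kos(W)=W'\boxtimes\rb$ for a complex $W'$ on $X$. This equals $\Kos(\cH)$ where $x\neq z$. By symmetry, $\Kos(\cH)\cong\rb\boxtimes W'$ where $y\neq z$. So on $X\setminus z$ we have
\[
\Kos(\cH)(z,-)\cong\Kos(\cH)(x_0,-)\cong W'_{x_0}\otimes\rb .
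\]
Restricting \eqref{main} to $x=z$, we see that $\Kos(\cC)|_{X\setminus z}$ is the cone of a map $W'_z\otimes\rb\to W'_{x_0}\otimes\rb$.

By Lemmas \ref{legs} and \ref{hartogs}, the exact functor $M\mapsto\rb\otimes M$ from modules to sheaves on $X\setminus z$ is fully faithful. So each cohomology sheaf $\cK$ of $\Kos(\cC)$ sits in a sequence
\begin{equation}\label{ext}
0\to\rb\otimes M_1\to\cK\to\rb\otimes M_2\to0
\end{equation}
which is defined and exact on $X\setminus z$. There is also such a sequence for a second point $z'$. By Lemma \ref{hartogs}, \eqref{ext} therefore extends to a complex of sheaves on $X$.

On $X\setminus z'$, the successive extensions of sheaves $\rb\otimes M$ are closed under kernels and cokernels, by full faithfulness and induction on the length. The cohomology of \eqref{ext} belongs to this class and is supported at $z$, so it is zero. Hence $\cK$ is lisse. Then $\Kos(\cC)$ is lisse, and so is $\cC$ by Step 1.

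\emph{Step 3: the degree.} By \eqref{stalkW}, the pullback of $\cC$ to $B_1^\circ$ is the restriction of the complex $H_*(\Qp,\sigma_{(0,1)}\otimes\psi_t^{-1})[-4]$ on $B_1$. The stalk of the latter at $t=0$ vanishes, by Proposition \ref{nondeg} and \eqref{stalkW} with $a=0$. So Lemma \ref{legs}$(i)$ gives
\[
R\Gamma_c(B_1^\circ,\cC)=H_*(\Qp,\sigma_{(0,1)}\otimes E/\cO_E)[-5],
\]
where $b\in\Qp$ acts on $E/\cO_E$ by $(1+u)^{-b}$. This module is divisible over $\Fp[\![p^{-j}\Zp]\!]$, so it is injective for each $p^{-j}\Zp$. Thus only $H_1$ survives, and the complex lies in degree $4$. By Lemma \ref{legs}$(ii)$, $\cC$ lies in degree $3$.

\emph{Step 4: $\cC$ is $\rho$-typic.} By \eqref{main}, $\cH$ is now lisse in $y$, hence also in $x$. So $\cH(z,-)\cong\cH(x_0,-)=W(x_0,-)$, compatibly with $S$. The restriction of \eqref{main} to $x=z$ is therefore a short exact sequence in degree $3$. It presents $\cC$ as a quotient of $W(x_0,-)$.
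\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
The cone of $\lambda^*\lambda_*T\cF\to T\cF$ vanishes away from $\cW$, by \eqref{shimura} and Corollary \ref{support}. At $\cW$, the stalks of $T\cF$ with $ab=0$ vanish by Proposition \ref{nondeg}, and the torus identifies the others with $\cC$. So the cone vanishes there too. The remaining assertions follow from the same description.
\end{proof}

\section{Locality}\label{locality}

Given a global datum, fix $y\in X(C)$ and let $\cK$ be the pullback of $\Kos(T_y\cF)[2]$ to $\Bun'_0$. Write $\cC=\rho\otimes_{\widehat S}m[-3]$, and put $n=\Kos(m)^{\oplus3}$ and $\tau=\Kos(\Pi)^{\oplus3}$. Both lie in degrees $\geq0$, and $\tau^0:=H^0(\tau)=\pi_\m^{\oplus3}$. On the locus of trivial bundles, which is $(B_2^3\setminus0)/G$, the complex $\cK$ is the pullback of $\tau\otimes_k\Lambda$.

\begin{pro}\label{split}
The complex $\cK$ is split with multiplicity $n[-19]$, and $n^0:=H^0(n)$ is nonzero.
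\end{pro}
\begin{proof}
Apply Proposition \ref{wedge} to $\cF$ with $d=4,7,10$, and use Theorem \ref{Cthm}. We find that $T^{10}\cF$ is supported at $\cO(3)^3$ and $\cW(3)$. The first bundle has no nonzero map to $\cO(2)$. At the second, $T^{10}\cF$ is nondegenerate and lies in degree $21$. Its stalk at $(1,1)$ is $(k^3)^{\otimes10}\otimes m$. Here $S_{10}$ acts trivially on $m$, and all ten actions of $A$ on $m$ are given by $\rho$. So by \eqref{mackey} the pullback of $T^{10}\cF$ to $\Bun'_9\times X^{10}$ is
\[
\cP\boxtimes(\rho^{\boxtimes10}\otimes_{\widehat S}m)[-21],
\]
with the $s_i$ permuting the factors $\rho$. This is an isomorphism of shifted sheaves of $S$-modules, so we may apply $\Kos$. The first claim follows from \eqref{koszul}.

If $n^0=0$, then $m=0$ since $m$ is torsion. Then $\cK=0$ by the faithfulness of $T'^9$, contradicting $\pi_\m\neq0$.
\end{proof}

From now on we omit the shift by $19$, which is the same for all data.

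\begin{thm}\label{compare}
Let $\pi_1,\pi_2$ be the representations attached to two global data with local parameter $\rb$. Then $\pi_1^{\oplus d_1}\cong\pi_2^{\oplus d_2}$ for some $d_1,d_2\geq1$.
\end{thm}
\begin{proof}
We index the above objects by $i=1,2$. Fix $\xi\in(B_2^3\setminus0)(C)$ and an open pro-$p$ subgroup $I\subset G$.

\emph{Step 1: equivariance.} Let $M_1,M_2$ be complexes of modules in degrees $\geq0$. A map $\cK_1\otimes M_1\to\cK_2\otimes M_2$ induces, on $H^0$ of the stalks at $\xi$, a map
\[
\tau_1^0\otimes_kH^0(M_1)\to\tau_2^0\otimes_kH^0(M_2).
\]
Translating $\xi$ by $g\in G$ conjugates this map by $g$. By Lemma \ref{liouville}$(i)$, the map is constant along each line $B_2$ parallel to a coordinate axis that misses the origin. Any two points of $B_2^3\setminus0$ are joined by a chain of such lines. So the map is independent of $\xi$, and is therefore $G$-equivariant. The same holds with the indices exchanged and for direct sums.

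\emph{Step 2: comparing the multiplicities.} Theorem \ref{lift} lifts the exchange $n_1\otimes n_2\to n_2\otimes n_1$ to a map
\[
\Theta\colon\cK_1\otimes n_2\to\cK_2\otimes n_1 .
\]
The inverse exchange also lifts, and both composites are the identity plus a nilpotent. So $\Theta$ is an isomorphism. By Step 1 it gives an isomorphism
\[
(\tau_1^0)^I\otimes_kn_2^0\cong(\tau_2^0)^I\otimes_kn_1^0 .
\]
Let $e_i=\dim(\tau_i^0)^I$, which is finite and positive. As a complex of $k$-vector spaces, $\tau_i$ has $(\tau_i^0)^I$ as a direct summand. Composing the stalks of $\Theta^{\pm1}$ at $\xi$ with these inclusions and projections, we obtain maps
\[
\mu\colon n_2^{\oplus e_1}\to n_1^{\oplus e_2},\qquad\mu'\colon n_1^{\oplus e_2}\to n_2^{\oplus e_1}
\]
which are mutually inverse on $H^0$.

\emph{Step 3: comparing the representations.} Lift $\mu$ and $\mu'$ to maps $\phi\colon\cK_2^{\oplus e_1}\to\cK_1^{\oplus e_2}$ and $\phi'\colon\cK_1^{\oplus e_2}\to\cK_2^{\oplus e_1}$. Put $R=(\tau_2^0)^{\oplus e_1}$ and $R'=(\tau_1^0)^{\oplus e_2}$. Step 1 gives $G$-equivariant maps $\phi^0\colon R\otimes\Lambda\to R'\otimes\Lambda$ and $\phi'^0\colon R'\otimes\Lambda\to R\otimes\Lambda$.

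Under $\Theta$, the endomorphism $\phi'\phi\otimes1$ of $\cK_2^{\oplus e_1}\otimes n_1$ corresponds to $1\otimes\mu'\mu$ plus a map killed by $w$. So $\phi'^0\phi^0\otimes1$ is unipotent on $R\otimes_kn_1^0$. On $I$-invariants, $\phi^0$ and $\phi'^0$ are square matrices of size $e_1e_2$ over $\Lambda_*$. Their product acts injectively on $(n_1^0)^{\oplus e_1e_2}\neq0$. By McCoy's theorem both determinants are nonzero.

Let $D\subset\Hom_k(R^I,R'^I)$ be the image of $\Hom_G(R,R')$. By admissibility, $\phi^0$ is a compatible system of finite matrices over $\Lambda_*$, one for each compact open subgroup. Applying any $k$-linear form $\Lambda_*\to k$ to the entries gives a $G$-map $R\to R'$. So the matrix of $\phi^0$ on $I$-invariants lies in $D\otimes_k\Lambda_*$, and the determinant is a nonzero polynomial on $D$.

Over some finite extension $k'/k$ there is therefore a $G$-map $R_{k'}\to R'_{k'}$ that is injective on $I$-invariants, hence injective. Using $\phi'^0$ and enlarging $k'$, we also get an injection in the other direction. By admissibility both are isomorphisms. Restricting scalars to $k$ finishes the proof.
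\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
An admissible representation over $k$ is a finite direct sum of indecomposable ones, because each nonzero summand has nonzero $I$-invariants. The endomorphism ring of an indecomposable one is profinite without nontrivial idempotents, hence local. So the Krull--Schmidt theorem holds. By Theorem \ref{compare}, the vectors of multiplicities of indecomposable summands of the various $\pi_\m$ are proportional. Let $\pi(\rb)$ correspond to the primitive integral vector on their common ray.
\end{proof}

\begin{rem}
The proof of Theorem \ref{Cthm} relies on the fact that, in rank three and over $\Qp$, extension by zero of the Igusa sheaf has the Hecke property, with $\cW$ as the only new stratum. In higher rank one expects the eigensheaf to have stalks that no Igusa variety sees. A further idea is needed to construct them.
\end{rem}

\begin{que}
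Is $\pi(\rb)$ irreducible?
\end{que}

\end{document}
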